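\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\h}{\mathfrak h}
\newcommand{\Q}{\mathbb Q}
\newcommand{\W}{\mathcal W}
\newcommand{\tM}{\widetilde{\mathcal M}}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cG}{\mathcal G}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cD}{\mathcal D}
\newcommand{\sD}{\mathscr D}
\newcommand{\bc}{\mathbf c}
\newcommand{\be}{\mathbf e}
\newcommand{\proofpart}[2]{\par\medskip\noindent\emph{Part #1: #2.}\ }
\DeclareMathOperator{\red}{red}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\ph}{ph}
\DeclareMathOperator*{\Res}{Res}
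\DeclareMathOperator*{\crit}{crit}

\title{Point insertion, Riemann--Roch and a mirror formula\\ for open FJRW theories in genus zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Tessler and Zhao used point insertion to define genus-zero open FJRW intersection numbers for $(x_1^r+\dots+x_m^r,\mathbb Z/r\mathbb Z)$, for every odd $m$ and every number $\h+1\le r/2$ of boundary states. They gave a recursive procedure which computes these numbers when $m=1$. We compute them, with descendants, for all $r$, $\h$ and odd $m$: after an explicit mirror map, the potential is a critical value of an explicit hypergeometric series. The formula extends to all Pontryagin classes of the open Witten bundle. For odd $r=m\ge5$ it gives an open Landau--Ginzburg/Calabi--Yau correspondence in dimension $r-2$. The main geometric step is a version of Chiodo's formula on the moduli space glued by point insertion.
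\end{abstract}

\section{Introduction}

Witten's $r$-spin theory \cite{Wi} and its generalization by Fan, Jarvis and Ruan \cite{FJR} attach intersection numbers on moduli spaces of curves to a quasi-homogeneous singularity with a group of symmetries. For the pair $(x_1^r+\dots+x_m^r,\mathbb Z/r\mathbb Z)$, the narrow genus-zero numbers are integrals of $\psi$-classes against $c_W^m$, where $c_W$ is the Euler class of the Witten bundle. Chiodo and Ruan \cite{CR} expressed them by hypergeometric series for the quintic, and Chiodo, Iritani and Ruan \cite{CIR} treated other Calabi--Yau hypersurfaces. These mirror formulas underlie the Landau--Ginzburg/Calabi--Yau (LG/CY) correspondence.

Intersection theory on moduli spaces of disks began with Pandharipande, Solomon and Tessler \cite{PST}. Buryak, Clader and Tessler \cite{BCT} constructed and solved an open $r$-spin theory with one boundary state. Gross, Kelly and Tessler proved mirror theorems for this theory and for Fermat polynomials in two variables with the maximal group \cite{GKT1,GKT2}.

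Tessler and Zhao \cite{TZ1,TZ2} introduced point insertion. For every $r\ge2$, $0\le\h\le\lfloor r/2\rfloor-1$ and odd $m$, they used it to define open intersection numbers
\[
\left\langle\tau^{a_1}_{d_1}\cdots\tau^{a_l}_{d_l}\sigma^{b_1}\cdots\sigma^{b_k}\right\rangle_0^{\frac1r,\mathrm o,\h,m},
\qquad 0\le a_i\le r-1,\quad b_i\in\{r-2,r-4,\dots,r-2-2\h\}.
\]
They proved that these numbers are independent of choices and satisfy topological recursion relations (TRRs). For $m=1$ they showed that the TRRs, a vanishing result and some initial values determine all the numbers. For $m\ge3$ they proved vanishing for even $k$, and left the calculation for odd $k$ open. For the quintic they conjectured agreement with a series of Walcher \cite{Wa}, in the form proposed by Aleshkin and Liu \cite{AL}. The case $m=1$, $\h=0$ has since been extended to genus one \cite{TZ3}. See \cite{GKT3} for a recent survey.

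In this paper we solve the whole family of theories by one formula.

\subsection{Main results}

Fix $r$, $\h$ and $m=2n+1$. Write $\sigma_h=\sigma^{r-2-2h}$ for $0\le h\le\h$, and let
\[
F(t,s)=\sum_{k,l\ge0}\frac1{k!\,l!}\sum
\left\langle\tau^{a_1}_{d_1}\cdots\tau^{a_l}_{d_l}\sigma_{h_1}\cdots\sigma_{h_k}\right\rangle_0^{\frac1r,\mathrm o,\h,m}
t^{a_1}_{d_1}\cdots t^{a_l}_{d_l}\,s_{h_1}\cdots s_{h_k}
\]
be the open potential. Take new variables $y^a_d$ and $v_h$, with the same ranges of indices, and put $f=\sum y^a_dx^az^d$. Let $\phi_0,\dots,\phi_{r-1}$ be a basis of $\Q^r$. Define a linear map $\red$ and a series $\cI$ by
\begin{equation}\label{eq:I}
\red(x^{a+rq})=\prod_{i=0}^{q-1}\left(-\Big(\frac{a+1}r+i\Big)z\right)^{m}\phi_a\quad(0\le a<r),
\qquad
\cI(y,z)=-z\red\big(\exp(-f/z)\big).
\end{equation}
The \emph{mirror map} is the change of variables $t=y+O(y^2)$ given by
\begin{equation}\label{eq:mirror}
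\sum_{a,d}t^a_d(y)\,z^d\phi_a=z\phi_0+[\cI(y,z)]_+,
\end{equation}
where $[\ ]_+$ keeps the non-negative powers of $z$.

Put $\varpi_e=(e-1)!!/2^{e/2}$ for even $e\ge0$ and $\varpi_e=0$ for odd $e$, with $(-1)!!=0^0=1$. Set
\begin{equation}\label{eq:G}
G(y,v)=\sum_{k\ge1,\,l\ge0}\frac1{k!\,l!}\sum(-1)^{j+d_1+\dots+d_l}\,\frac{(k-1)!}{j!}\,\varpi_e^{\,m-1}\;
y^{a_1}_{d_1}\cdots y^{a_l}_{d_l}\,v_{h_1}\cdots v_{h_k}.
\end{equation}
Here
\[
j=\frac{\sum(h_i+1)-\sum a_i-1}{r},\qquad e=k-1-2j,
\]
and the inner sum is over the indices for which $j$ is a non-negative integer and $me+2\sum d_i=k+2l-3$. Define $\cG$ by $\cG(t(y),v)=G(y,v)$. For $u=(u_0,\dots,u_\h)$, let $t+u$ denote the result of adding $u_h$ to $t^h_0$ for each $h\le\h$.

\begin{thm}\label{thm:main}
For all $r\ge2$, all $0\le\h\le\lfloor r/2\rfloor-1$ and all odd $m$,
\begin{equation}\label{eq:main}
F(t,s)=\crit_{u,v}\Big(\cG(t+u,v)-\sum_{h=0}^{\h}u_hs_h\Big).
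\end{equation}
\end{thm}

The series $\cG$ equals $\sum_ht^h_0v_h$ up to terms of order at least three. So there is a unique formal critical point $(u,v)$ vanishing at $t=s=0$, and $\crit$ denotes the value there. In particular every correlator is a finite sum over trees of products of coefficients of \eqref{eq:mirror} and \eqref{eq:G}.

We deduce Theorem \ref{thm:main} from a more general result (see Theorem \ref{thm:twisted} for the precise statement).

\begin{thm}\label{thm:intro2}
A formula of the form \eqref{eq:main} computes all integrals of $\psi$-classes and Pontryagin classes of the open Witten bundle against the open Witten class.
\end{thm}

Now let $r=m\ge5$ be odd and $\h=(r-3)/2$. For a single variable $y$ put
\[
I_a(y)=\sum_{q\ge0}\frac{y^{a+rq}}{(a+rq)!}\prod_{i=0}^{q-1}\Big(\frac{a+1}r+i\Big)^r,
\qquad
\cT(y)=2^{\h}\sum_{d>0\text{ odd}}\frac{((d-2)!!)^r}{(rd-2)!!}\,y^{rd/2-1}.
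\]
Define operators $\cD_i=g_i(y)\frac d{dy}$ recursively by $\cD_i\cdots\cD_1(I_i/I_0)=1$.

\begin{cor}\label{cor:CY}
For $s=\cD_\h\cdots\cD_1(\cT/I_0)=\sqrt y+\cdots$ we have
\[
-\sum_{k}\left\langle\sigma^{r-4}(\sigma^1)^k\right\rangle_0^{\frac1r,\mathrm o,\h,r}\frac{s^k}{k!}=\frac{I_1(y)}{I_0(y)}.
\]
Under $Q^{1/2}=y^{-r/2}$, the series $\cT^{CY}=2\sum_{d>0\text{ odd}}\frac{(rd)!!}{(d!!)^r}Q^{d/2}$ continues analytically to the sum of $(-1)^\h2^{1-\h}y\cT$ and a linear combination of $yI_0,\dots,yI_{r-2}$.
\end{cor}

The series $\cT^{CY}$ governs the disk invariants of the real Calabi--Yau hypersurface of degree $r$. This is proved in \cite{PSW} for $r=5$, and in \cite{Po} for one-point invariants defined by localization. For $r=5$ the corollary is the conjecture of \cite{AL,TZ2}, with the potential of \cite{AL} understood as the critical value of $F$ in the boundary variable.

All our results concern genus zero and odd $m$, which is the range in which \cite{TZ2} defines the numbers.

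\subsection{The method}

The extra $m-1$ copies of the Witten bundle contribute a power of its top Pontryagin class. We replace this class by an invertible multiplicative class, derive a differential equation for the deformed theory, and extract the top degree at the end. In closed theories this strategy is due to Coates and Givental \cite{CG}. Realizing the deformation by a differential operator on a hypergeometric series is an idea of Coates, Corti, Iritani and Tseng \cite{CCIT}, used for closed FJRW theory in \cite{CR,CIR}. An algebraic Givental-type action on solutions of the open WDVV equations appears in \cite{ABB}.

The difficulty in the open case is that the glued moduli space carries no family of curves, since the curve jumps at each gluing face. Hence Grothendieck--Riemann--Roch does not apply to it. We construct a complexification whose cohomology injects into that of its irreducible components, and assemble Chiodo's formula \cite{Ch} from the components.

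\subsection{Structure of the paper}

Section \ref{sec:review} recalls what we use from \cite{TZ1,TZ2}. Section \ref{sec:RR} derives the differential equation from the geometry. Section \ref{sec:B} shows that the right-hand side of \eqref{eq:main} satisfies the same equation, and Section \ref{sec:base} compares the initial values. Section \ref{sec:end} completes the proofs.

\section{Review of the point insertion theories}\label{sec:review}

Cohomology has rational coefficients, so we identify the cohomology of an orbifold with that of its coarse space. We put $H=\h+1$, so that $2H\le r$.

\subsection{The glued moduli space}

A collection $B$ of $k$ boundary twists and $I$ of $l$ internal twists is \emph{admissible} if $k+2l\ge3$ and
\begin{equation}\label{eq:rank}
e=\frac{2\sum a_i+\sum b_i-(r-2)}{r}
\end{equation}
is an integer congruent to $k+1$ modulo $2$. Legal graded $r$-spin disks with these twists form a compact orbifold with corners. Its Witten bundle has real rank $e$. The fiber is the space of real sections of the Serre dual $J$ of the spin bundle on the doubled disk. For $b_i=r-2-2h_i$, the number $e$ in \eqref{eq:G} agrees with \eqref{eq:rank}; in particular it is non-negative.

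A \emph{graph} $\mathbf G$ with markings $(B,I)$ is a tree whose vertices are disks with admissible collections of tails. An edge, called a \emph{dashed line}, joins an internal tail $\star$ of twist $h\le\h$ to a boundary tail $\diamond$ of twist $r-2-2h$. We call $\star$ an \emph{inserted point}. The remaining tails are the markings. No vertex may have as its only tails one inserted point and one boundary tail.\footnote{The wording of \cite[Definition 2.14]{TZ2} excludes such a vertex only if its boundary tail lies on a dashed line. The additional graphs this would allow cannot be reached from the one-vertex graph by point insertions, and they are not counted in the proofs of \cite[Lemma 4.8, Proposition 6.7]{TZ2}. We follow the proofs.} Two inserted points alone are not admissible, because $2h+2h'<2r-2$. Consequently:
\begin{equation}\label{eq:stable}
\text{if internal markings are counted twice, every vertex has at least three tails.}
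\end{equation}

Each graph gives a \emph{piece}, the product of the moduli spaces of its vertices. Consider a boundary node whose illegal half has twist $2h\le2\h$, and whose legal side is not just one inserted point. Point insertion detaches the node. It turns the legal half into a tail $\diamond$, and attaches to the illegal half a disk bubble carrying a new point $\star$ of twist $h$. This identifies a face of one piece with a face of another.

Gluing along these faces produces a space $\tM=\tM_{B,I}$. The Witten bundles and cotangent lines glue to bundles $\W$ and $\mathbb L_i$. The bundle $\W$ is relatively oriented. On each piece the orientation is the product of those of the vertices, multiplied by $-1$ for each dashed line \cite[Section 2.3]{TZ2}.

\subsection{The open Witten class and twisted correlators}

The boundary of $\tM$ consists of disks with a contracted boundary, or with an illegal half-node of twist greater than $2\h$. A multisection of $\W$ is \emph{canonical} if it respects the gluing and is positive, with respect to the grading, at contracted boundaries and on certain boundary arcs of the disks near the other boundary strata.

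Canonical multisections exist and do not vanish near $\partial\tM$, and positivity is preserved by linear homotopies \cite[Theorem 3.9 and its proof]{TZ2}. They define an Euler class with compact support in the interior. Its dual is the \emph{open Witten class} $[\W]\in H_{k+2l-3-e}(\tM)$ \cite[Remark 3.11]{TZ2}. We use two properties, on which the proof of \cite[Theorem 4.1]{TZ2} also rests.

\begin{itemize}
\item[(W1)] Positivity is imposed on one disk at a time. Hence, on a union of pieces which is a product, a canonical multisection may be replaced by a sum of canonical multisections of the factors.
\item[(W2)] Suppose that a sphere is attached to a disk at an internal node, with twist $a\in[0,r-1]$ on the disk and $r-2-a$ on the sphere. Along this locus there is an exact sequence $0\to W\to\W\to\W_0\to0$, where $W$ and $\W_0$ are the Witten bundles of the sphere and of the rest. With the complex orientation on the normal direction, the induced relative orientation is the product orientation \cite[Proposition 2.9, Lemma 4.7]{TZ2}. Positivity depends only on the image in $\W_0$. Hence the relative Euler class restricts to the product of $c_W$ and the relative Euler class of $\W_0$.
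\end{itemize}

We orient $\W\oplus\W$ by $o\wedge o$, where $o$ is a local orientation of $\W$. This convention is compatible with the complex orientation in (W2). The Euler class of $\W\oplus\W$ is then the Pontryagin class $p_{e/2}(\W)$ for even $e$, and is zero for odd $e$. A canonical multisection of one copy of $\W$ is already non-zero near the boundary. Therefore
\begin{equation}\label{eq:top}
\left\langle\prod\tau^{a_i}_{d_i}\prod\sigma^{b_i}\right\rangle_0^{\frac1r,\mathrm o,\h,2n+1}
=[\epsilon^{ne/2}]\int_{[\W]}\Big(\sum_i\epsilon^ip_i(\W)\Big)^n\prod\psi_i^{d_i},
\end{equation}
where $[\epsilon^i]$ denotes a coefficient.

More generally, let $\bc(\xi)\in1+\epsilon\,\xi\,\Q[\xi][[\epsilon]]$, and write $\log\bc(-\xi)=\sum_{d\ge1}\epsilon_d\xi^d$. If $\bc$ is even in $\xi$, put
\[
\bc(\W)=\exp\sum_{d}\epsilon_d\ph_d,\qquad \ph_d=\tfrac{d!}{2}\ch_d(\W\otimes\mathbb C).
\]
Let $F^\bc(t,s)$ be the potential of the numbers $\int_{[\W]}\bc(\W)\prod\psi_i^{d_i}$. The integrand of \eqref{eq:top} corresponds to $\bc=(1+\epsilon\xi^2)^n$, and $F^1$ is the potential for $m=1$.

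\subsection{Closed extended theories and the recursion relations}

For a series $\be(\xi)$, let $\be(W)$ be the product of its values on the Chern roots of the closed Witten bundle. Define closed correlators by integrating $\be(W)\prod\psi_i^{d_i}$ over $\overline M_{0,N}$, allowing one marking of twist $-1$. For $\be=\xi^m$ these are the closed extended correlators of \cite{TZ2}; the factor $r$ there accounts for the generic isotropy. With double brackets denoting generating series in $t$, put
\[
\cJ(t)=-z\phi_0+\sum_{a,d}t^a_dz^d\phi_a+\sum_{a=0}^{r-1}\sum_{d\ge0}\frac{\langle\!\langle\tau^{r-2-a}_d\rangle\!\rangle}{(-z)^{d+1}}\,\phi_a,
\qquad
C^c_{a,d}(t)=\langle\!\langle\tau^a_d\tau^{r-2-c}_0\rangle\!\rangle .
\]
The closed theory which accompanies $F^\bc$ has $\be=\xi\,\bc(\xi)$.

Write $\partial_{a,d}=\partial/\partial t^a_d$. For $w=\sum_{a}\sum_{d\in\mathbb Z}w^a_dz^d\phi_a$ put
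\[
D_w=\sum_a\sum_{d\ge0}w^a_d\,\partial_{a,d}.
\]
Given a potential $\Phi(t,s)$, let $\tilde t$ be obtained from $t$ by replacing $t^h_0$ with $t^h_0-\partial\Phi/\partial s_h$ for all $h\le\h$. The symbol $\partial$ alone stands for the derivative in any one of the variables $t^a_d,s_h$.

In this notation the two TRRs of \cite[Theorem 4.1]{TZ2} say that $\Phi=F^1$ satisfies
\begin{equation}\label{eq:TRR}
\partial\,\partial_{a,d+1}\Phi=\sum_{c=0}^{r-1}C^c_{a,d}(\tilde t)\,\partial\,\partial_{c,0}\Phi,
\qquad\text{that is,}\qquad
D_{z(\partial_{a,d}\cJ)(\tilde t)}\,\partial\Phi=0 .
\end{equation}
Indeed, the signed sum over side contributions is the Taylor expansion of $C^c_{a,d}(\tilde t)$ about $t$. By \cite[Proposition 4.3]{TZ2} and $\langle\tau^h_0\sigma_h\rangle=1$, this potential also satisfies
\begin{equation}\label{eq:vanish}
\partial_{h,0}\Phi=s_h\qquad(0\le h\le\h).
\end{equation}

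\section{Chiodo's formula on the glued moduli space}\label{sec:RR}

Let $\beta_d(x)=B_{d+1}(x)/(d+1)$, where $B_{d+1}$ is the Bernoulli polynomial. Thus
\[
\beta_d(x+1)-\beta_d(x)=x^d,\qquad \beta_d(1-x)=(-1)^{d+1}\beta_d(x).
\]
Define a diagonal operator $\Theta$ by
\[
\Theta\phi_a=\Theta_a\phi_a,\qquad
\Theta_a=\sum_d\dot\epsilon_d\,\beta_d\Big(\frac{a+1}r\Big)z^d,\qquad \dot\epsilon_d=\frac{d\epsilon_d}{d\epsilon}.
\]

\begin{thm}\label{thm:RR}
If $\bc$ is even, then $\Phi=F^\bc$ satisfies, for every $\partial$,
\begin{equation}\label{eq:RR}
\partial\,\partial_\epsilon\Phi=D_{(\Theta-\Theta_0)\cJ(\tilde t)}\,\partial\Phi+D_{\partial(\Theta\cJ(\tilde t))}\,\Phi .
\end{equation}
\end{thm}

The proof occupies this section.

\subsection{The closed formula}

For a marking or half-node $p$ of twist $a$, put $\alpha_p=(a+1)/r$. In genus zero, Chiodo's theorem \cite[Theorem 1.1.1]{Ch} gives the following identity in $H^*(\overline M_{0,N})$ for $d\ge1$:
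\begin{equation}\label{eq:Chiodo}
d!\ch_d(W^\vee)=-\beta_d(\tfrac1r)\kappa_d+\sum_{p\in N}\beta_d(\alpha_p)\psi_p^d
-\sum_D\beta_d(\alpha_{p_D})\,\iota_{D*}\frac{\psi^d-(-\hat\psi)^d}{\psi+\hat\psi}.
\end{equation}
Here $D$ runs over the boundary divisors, and $p_D$ is one of the two half-nodes. The classes $\psi$ and $\hat\psi$ are the cotangent classes at $p_D$ and at the other half-node. The summand does not depend on the choice of $p_D$.

\begin{lem}\label{lem:closedRR}
If $\be=\bc$, not necessarily even, then $\partial_\epsilon\cJ=D_{\Theta\cJ}\cJ-\Theta\cJ$.
\end{lem}

\begin{proof}
Neither side has non-negative powers of $z$. Differentiating in $\epsilon$ inserts $\sum\dot\epsilon_d\,d!\ch_d(W^\vee)$ in each correlator. The $\psi$-term of the distinguished marking gives the negative part of $-\Theta\cJ$.

The bundle $W$ pulls back under forgetting a marking of twist $0$, so $\kappa_d$ amounts to an insertion $\tau^0_{d+1}$. The class $\bc(W)$ splits along each divisor, and
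\begin{equation}\label{eq:plus}
-\frac{z^d-(-\hat\psi)^d}{z+\hat\psi}=\Big[\frac{z^d}{-z-\hat\psi}\Big]_+ .
\end{equation}
Take $p_D$ on the side of the distinguished marking. Then the $\kappa$-term, the other $\psi$-terms and the divisor terms give the contributions to $D_{\Theta\cJ}$ of the three summands of $\cJ$.
\end{proof}

For even $d$ we can eliminate $\kappa_d$. Let $\mu$ be a distribution of total mass one on $N$. For a half-node $p$, let $\mu(p)$ be the mass on the far side of the node, and put
\[
\gamma(p)=\beta_d(\alpha_p)-(1-2\mu(p))\,\beta_d(\tfrac1r).
\]
If one marking $p_0$ has twist $r-2$ and all others have twist $0$, then $W=0$. Average \eqref{eq:Chiodo} for these twists over $p_0$, with weights $\mu$, and subtract the result from \eqref{eq:Chiodo} for the given twists. For even $d\ge2$ this yields
\begin{equation}\label{eq:rooted}
d!\ch_d(W)=\sum_{p\in N}\gamma(p)\psi_p^d-\sum_D\gamma(p_D)\,\iota_{D*}\frac{\psi^d-\hat\psi^d}{\psi+\hat\psi}.
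\end{equation}

\subsection{A complexification}

Fix $(B,I)$. For a vertex $\Gamma$ of a graph $\mathbf G$, let $N_\Gamma$ consist of its tails and the conjugates of its internal tails. Put $X_{\mathbf G}=\prod_\Gamma\overline M_{0,N_\Gamma}$.

For a dashed line $\ell=(\star,\diamond)$, let $A_\ell\subset X_{\mathbf G}$ be the divisor on which $\star$ and $\bar\star$ lie on a component with three special points. Contracting $\ell$ and dropping $\star,\diamond$ gives a graph $\mathbf G/\ell$. Discarding the three-pointed component and attaching $\diamond$ in its place identifies $A_\ell$ with a boundary divisor $A'_\ell\subset X_{\mathbf G/\ell}$. For different dashed lines these operations commute.

We attach each $X_{\mathbf G}$ along $\bigcup_\ell A_\ell$, in increasing order of the number of dashed lines, and obtain a compact polyhedron $X$. Doubling the disks defines a continuous map $\tM\to X$.

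\begin{lem}\label{lem:X}
\begin{itemize}
\item[(a)] The restriction map $H^*(X)\to\bigoplus_{\mathbf G}H^*(X_{\mathbf G})$ is injective.
\item[(b)] There is a class $\ch_d\in H^{2d}(X)$ which pulls back to $\ch_d(\W\otimes\mathbb C)$ on $\tM$, and to $\sum_\Gamma\ch_d(W_\Gamma)$ on each $X_{\mathbf G}$.
\end{itemize}
\end{lem}

\begin{proof}
(a) Filter $X$ by the number of dashed lines. By excision and induction, it suffices to show that $H^*(X_{\mathbf G},\bigcup_\ell A_\ell)\to H^*(X_{\mathbf G})$ is injective.

Forgetting $\bar\star$, and then replacing $\star$ by a bubble carrying $\star$ and $\bar\star$, retracts $X_{\mathbf G}$ onto $A_\ell$. By \eqref{eq:stable} this map is defined and sends each of the other divisors $A_{\ell'}$ into itself. If $A$ is a union of such other divisors, we get a retraction of $(X_{\mathbf G},A)$ onto $(A_\ell,A_\ell\cap A)$. So $H^*(X_{\mathbf G},A)\to H^*(A\cup A_\ell,A)$ is surjective. By the exact sequence of the triple, $H^*(X_{\mathbf G},A\cup A_\ell)\to H^*(X_{\mathbf G},A)$ is injective. Now add the divisors one at a time.

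(b) The Witten space of a collection of spin curves is the direct sum of the Witten spaces of the curves obtained by normalizing all Neveu--Schwarz nodes. Automorphisms act by $r$-th roots of unity on these summands. Let $Y_{\mathbf G}\to X_{\mathbf G}$ be the space of frames of the Witten space, modulo multiplication of the summands by arbitrary $r$-th roots of unity. This equivalence relation is closed and has finite classes, since the decomposition is only refined under specialization.

The nodes of $A_\ell$ and $A'_\ell$ are Neveu--Schwarz, and the discarded component has zero Witten space. So the identification $A_\ell\cong A'_\ell$ lifts canonically, and the $Y_{\mathbf G}$ glue to a space $Y$. The group $GL_e(\mathbb C)$ acts properly on $Y$, with finite stabilizers and quotient $X$. Hence $H^*_{GL_e}(Y)=H^*(X)$, and the universal Chern character defines $\ch_d$. The frame bundles of $\bigoplus W_\Gamma$ and of $\W\otimes\mathbb C$ map equivariantly to $Y$, which proves the claim.
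\end{proof}

\subsection{Cotangent and divisor classes on $X$}

Call a \emph{node} of $\mathbf G$ either a dashed line, or a boundary divisor of $X_{\mathbf G}$ other than the $A_\ell$. Under contraction of $\ell$ we make the following identifications:
\begin{itemize}
\item $\ell$ is identified with $A'_\ell$, and every other dashed line with itself;
\item a divisor $D$ meeting $A_\ell$ is identified with the divisor $D'$ for which $D'\cap A'_\ell=D\cap A_\ell$.
\end{itemize}
The resulting equivalence classes are the \emph{node classes}.

A divisor is given by a partition of some $N_\Gamma$ into two parts. We call it \emph{real} if both parts are invariant under conjugation, and we also call dashed lines real. We call a divisor \emph{internal} if one part consists of unconjugated internal tails, and the other part is not its conjugate. Both properties are constant on a node class.

\begin{lem}\label{lem:unique}
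A node class has at most one member in each graph.
\end{lem}

\begin{proof}
View $\mathbf G$ as a tree with one leaf for each boundary marking and two for each internal marking. By \eqref{eq:stable} this tree is stable. A real node is either an inner edge of it, or a splitting of a vertex into two stable vertices. So distinct real nodes induce distinct partitions of the markings. The partition is constant on a node class.

A non-real divisor separates some conjugate pairs. If it separates the pair belonging to $\ell$, then it misses $A_\ell$. So all members of its class separate the same pairs in the same way; here inserted points in different graphs are identified through the classes of their dashed lines. Two members in one graph therefore belong to the same vertex. Every other tail of that vertex lies on the side of the markings reached through it, and this side is also constant on the class.
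\end{proof}

The cotangent lines at the markings and their conjugates glue over $X$. The cotangent line at the inserted point of $\ell$ is canonically trivial on $A_\ell$. We extend it by the trivial bundle over the graphs which do not contain $\ell$, and do the same for $\bar\star$. This defines classes $\psi_p\in H^2(X)$ for all markings, all inserted points, and their conjugates.

For a node class $\nu$, consider the following line bundle with a section on $X_{\mathbf G}$:
\begin{itemize}
\item $\cO$ with the section $1$, if $\nu$ has no member in $\mathbf G$;
\item $\cO(D)$ with its tautological section, if the member is a divisor $D$;
\item $\mathbb L_\diamond^{-1}(A_\ell)$ with the zero section, if the member is a dashed line $\ell=(\star,\diamond)$.
\end{itemize}
These glue by the canonical isomorphisms, which commute with further restriction. The only case to check is the gluing $A_\ell\cong A'_\ell$ for $\ell\in\nu$. There both bundles are the product of the two tangent lines at the node of $A'_\ell$, because the tangent line to the three-pointed component is trivial.

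Let $Z_\nu\subset X$ be the zero set of the section, and let $\theta_\nu\in H^2(X,X\setminus Z_\nu)$ be the relative first Chern class. Choose a half-node $p_\nu$. If $\nu$ contains a dashed line, choose it on the side of $\star$. The cotangent lines at $p_\nu$ and at the opposite half-node glue over $Z_\nu$, provided that on a graph containing $\ell\in\nu$ we use $\cO(-A_\ell)$ and $\mathbb L_\diamond$ in their place. Let $\psi,\hat\psi\in H^2(Z_\nu)$ be their Chern classes. For even $d\ge2$ define
\[
\Xi_\nu=\theta_\nu\cup\frac{\psi^d-\hat\psi^d}{\psi+\hat\psi}\in H^{2d}(X),
\]
extending the second factor to a neighbourhood of $Z_\nu$.

Now fix one marking, the \emph{root}. At each vertex consider the tail through which the root is reached. If it is a boundary tail, give it mass $1$. If it is internal, give mass $\frac12$ to it and to its conjugate. The resulting numbers $\gamma(p)$ and $\gamma(p_\nu)$ are unchanged by contraction.

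\begin{prop}\label{prop:glued}
For even $d\ge2$ we have, in $H^*(X)$,
\[
d!\ch_d=\sum_p\gamma(p)\psi_p^d-\sum_\nu\gamma(p_\nu)\,\Xi_\nu ,
\]
where $p$ runs over the markings, the inserted points and their conjugates.
\end{prop}

\begin{proof}
By Lemma \ref{lem:X} we may restrict to $X_{\mathbf G}$ and compare with the sum of \eqref{eq:rooted} over the vertices. All terms match directly, except those of \eqref{eq:rooted} which belong to $A_\ell$ and to $\diamond$, for a dashed line $\ell$. Let $\nu$ be the class of $\ell$.

The half-node of $A_\ell$ opposite the bubble has coefficient $\gamma(p_\nu)=-\gamma(\diamond)$. Its cotangent class is the restriction of $-[A_\ell]$, and the cotangent class on the bubble is zero. So the two terms add up to $\gamma(p_\nu)([A_\ell]^d-\psi_\diamond^d)$. On $X_{\mathbf G}$ we have $\psi=-[A_\ell]$, $\hat\psi=\psi_\diamond$ and $\theta_\nu=-(\psi+\hat\psi)$. Hence this is also the restriction of $-\gamma(p_\nu)\Xi_\nu$.
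\end{proof}

\subsection{Proof of Theorem \ref{thm:RR}}

Take as root the marking created by $\partial$. Differentiating in $\epsilon$ inserts $\sum\dot\epsilon_d\ph_d$. We pull Proposition \ref{prop:glued} back to $\tM$ and integrate it against $\bc(\W)\prod\psi_i^{d_i}$ over $[\W]$.

\proofpart{1}{Terms which vanish}
The cotangent line at a boundary marking has a real structure over $\tM$, so its rational Chern class vanishes. If $\nu$ is real, the same holds for $\psi$ and $\hat\psi$ over the preimage of $Z_\nu$. Since $d\ge2$, the class $\Xi_\nu$ then pulls back to zero.

A node of a doubled disk is real, internal, conjugate to an internal node, or a contracted boundary. So for every class $\nu$ not of the first three kinds, the preimage of $Z_\nu$ is empty or consists of disks with a contracted boundary. It misses the support of the relative Euler class, and $\nu$ contributes zero.

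Complex conjugation, combined with the exchange of conjugate tails, is an involution of $X$ which fixes the image of $\tM$. As $d$ is even, it exchanges each remaining term with its conjugate. Thus $\ph_d$ may be replaced by
\begin{equation}\label{eq:three}
\sum_{i\in I}\gamma(i)\psi_i^d+\sum_\star\gamma(\star)\psi_\star^d-\sum_{\nu\text{ internal}}\gamma(p_\nu)\,\Xi_\nu ,
\end{equation}
where we take $p_\nu$ on the side of the disk.

\proofpart{2}{Inserted points}
A dashed line $\ell=(\star,\diamond)$ divides the markings into $(B_1,I_1)$ and $(B_2,I_2)$. The pieces containing $\ell$ are the pieces of $\tM_{B_1,I_1\cup\{\star\}}\times\tM_{B_2\cup\{\diamond\},I_2}$, except those in which $\star$ lies on a disk whose only other tail is a boundary tail. On the exceptional pieces $\mathbb L_\star$ is canonically trivial. They are attached to the others along the face where $\star$ bubbles off.

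Therefore, both in $\tM$ and in the product, $\psi_\star$ is the extension by zero of the same class on the common pieces, relative to that face. The two orientations differ by the sign of $\ell$. By (W1), the integral involving $\psi_\star^d$ is minus the product of two twisted correlators. One has the insertion $\tau^h_d$ at $\star$, and the other has $\sigma_h$ at $\diamond$.

\proofpart{3}{Internal nodes}
Let $\nu$ be internal, and suppose that its sphere carries $g$ inserted points. Cut the node and these $g$ dashed lines. As in \cite[Lemma 4.8]{TZ2}, this identifies the pieces of the preimage of $Z_\nu$, compatibly with the gluings, with those of
\[
\overline M_{0,N}\times\tM_0\times\tM_1\times\dots\times\tM_g .
\]
Here $\tM_0$ has the extra internal marking $p_\nu$, and each other $\tM_i$ has an extra boundary marking.

On coarse spaces the section defining $\theta_\nu$ is the smoothing parameter of the node, so it vanishes with multiplicity one. By (W1) and (W2), $\theta_\nu\cap[\W]$ is $(-1)^g$ times the product of $c_W$ and the open Witten classes of the factors. By the exact sequence in (W2), the class $\bc(\W)$ also splits as a product.

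\proofpart{4}{Summation}
Each term of \eqref{eq:three} is now expressed through a central open correlator with a distinguished internal point $p$. This point is a marking, an inserted point, or a half-node. By Parts 2 and 3 and \eqref{eq:plus}, the generating series of everything inserted at $p$ is $[z^d(\cJ(\tilde t)+z\phi_0)]_+$, with $z$ standing for $\psi_p$.

If the root is a marking of the central correlator other than $p$, then $\mu(p)=0$ and $\gamma(p)=\beta_d(\alpha_p)-\beta_d(\frac1r)$. Otherwise $\mu(p)=\frac12$ and $\gamma(p)=\beta_d(\alpha_p)$. These two cases give the two terms of \eqref{eq:RR}, since $z\phi_0$ is annihilated both by $\Theta-\Theta_0$ and by $\partial$. \qed

\section{The hypergeometric potential}\label{sec:B}

For any $\be$, define $\cI$ and the mirror map by \eqref{eq:I} and \eqref{eq:mirror}, now with
\[
\red(x^{a+rq})=\prod_{i=0}^{q-1}\be\Big(-\Big(\frac{a+1}r+i\Big)z\Big)\,\phi_a .
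\]
Unless stated otherwise, $\bc$ is even and $\be=\xi\,\bc$. Put $v(x)=\sum_hv_hx^{-h-1}$ and
\begin{equation}\label{eq:K}
\begin{gathered}
\cK=\sum_{k\ge1,\ l,j\ge0}\frac{(-1)^j(-z)^{1-l-j}}{k\;l!\,j!}\,\Pi_{k-1-2j}(z)\Res_{x=0}x^{rj}f^lv(x)^k\,dx,\\
\Pi_e(z)=\prod_{i=1}^{\lfloor e/2\rfloor}\bc\Big(\Big(\frac{e+1}2-i\Big)z\Big).
\end{gathered}
\end{equation}
Let $G=[z^0]\cK$ and $\cG(t(y),v)=G(y,v)$. Let $\hat F^\bc$ be the right-hand side of \eqref{eq:main} for this $\cG$.

Up to terms of order three, $G=\sum_hy^h_0v_h$. So the equations $\partial G/\partial v_h=0$ can be solved uniquely for $y^0_0,\dots,y^\h_0$. Let $\Lambda$ be the formal locus they define. The critical point in \eqref{eq:main} lies on $\Lambda$ and has $t+u=\tilde t$. The first derivatives of $\hat F^\bc$ in $t$ and $\epsilon$ are those of $\cG$ at this point. In particular $\hat F^\bc$ satisfies \eqref{eq:vanish}.

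\subsection{Differential operators}

Let $\cO=\Q[z^{\pm1}][[y,v,\epsilon]]$ and $\cO_+=\Q[z][[y,v,\epsilon]]$. A \emph{vector field} is a formal vector field in $y,v$ with coefficients in $\Q[[y,v,\epsilon]]$, such that each monomial occurs in only finitely many coefficients. We regard $D_w$ as a vector field through the mirror map. Let $\sD$ be the $\epsilon$-adic completion of the algebra generated by $\cO_+$ and the operators $z\eta$, for vector fields $\eta$.

\begin{prop}\label{prop:D}
For every $\cP\in z^{-1}\sD$ we have $\cP\cI=D_{\cP\cI}\,\cI$. Moreover, the restriction of $\cP\cK-D_{\cP\cI}\,\cK$ to $\Lambda$ contains only positive powers of $z$. The first assertion also holds for $\be=\bc$, with $\bc$ not necessarily even.
\end{prop}

To prepare the proof, let a subscript $0$ denote the value at $\epsilon=0$. Introduce the operators
\[
\nabla=\sum_{a,d}\frac ar\,y^a_d\frac{\partial}{\partial y^a_d}+\sum_h\frac{r-2-2h}{2r}\,v_h\frac\partial{\partial v_h},
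\qquad
U=\exp\sum_d\epsilon_dz^d\beta_d\big(\nabla+\tfrac1r\big),
\]
and the diagonal matrix $\Delta$ with entries $\exp\sum_d\epsilon_dz^d\beta_d(\frac{a+1}r)$.

The operator $\nabla+\frac1r$ acts by $\frac{a+1}r+q$ on the terms of $\cI_0$ coming from $x^{a+rq}$. It acts by $\frac{e+1}2$ on the terms of $\cK_0$ with $k-1-2j=e$. For even $d\ge2$ we have $\beta_d(\frac12)=\beta_d(1)=0$. Therefore
\begin{equation}\label{eq:U}
\Delta\cI=U\cI_0,\qquad \cK=U\cK_0 .
\end{equation}
With $L=\sum_d\dot\epsilon_dz^d\beta_d(\nabla+\frac1r)\in z^{-1}\sD$, it follows that at fixed $y$ and $v$,
\begin{equation}\label{eq:L}
\partial_\epsilon\cI=L\cI-\Theta\cI,\qquad \partial_\epsilon\cK=L\cK .
\end{equation}
Since $[\sD,\sD]\subset z\sD$ and $z\log U\in\epsilon\sD$, conjugation by $U$ preserves $\sD$ and is the identity modulo $\epsilon\sD$.

Write $x^H(1-v(x))=\prod_{i=1}^H(x-x_i)$ and $V(x,z)=f-x^r$. Then
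\[
\cK_0=z\Res_{x=0}\,\exp(-V/z)\log(1-v(x))\,dx=-z\sum_{i=1}^H\int_0^{x_i}\exp(-V/z)\,dx .
\]
Let $\delta=\prod_{i<i'}(x_i-x_{i'})$, and put $\cO'_+=\Q[z][[y,x_1,\dots,x_H]][\delta^{-1}][[\epsilon]]$. Define $\cO'\supset\cO$ in the same way with $\Q[z^{\pm1}]$. Vector fields act on both rings. Hence
\[
\mathcal B=\sum_i\exp(-V(x_i,0)/z)\,\cO'_+\subset\cO'
\]
is a $\sD$-module.

\begin{lem}\label{lem:WKB}
The restriction to $\Lambda$ of an element of $U\mathcal B$ contains no negative powers of $z$.
\end{lem}

\begin{proof}
Let $S_i$ be the solution, order by order in $\epsilon$, of
\[
\partial_\epsilon S_i=-\sum_d\dot\epsilon_d\frac{(-\nabla S_i)^{d+1}}{d+1},\qquad S_i|_{\epsilon=0}=V(x_i,0).
\]
Conjugation by $\exp(S_i/z)$ replaces $z\nabla$ by $z\nabla-\nabla S_i$. By the choice of $S_i$, the pole in $z$ cancels from $\exp(S_i/z)(\partial_\epsilon-L)\exp(-S_i/z)$, so this operator preserves $\cO'_+$. As $\partial_\epsilon U=LU$, we conclude that
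\begin{equation}\label{eq:WKB}
U\big(\exp(-V(x_i,0)/z)\,b\big)=\exp(-S_i/z)\,b',\qquad b'\in\cO'_+,\quad b'\equiv b\pmod\epsilon.
\end{equation}
This holds first for $b\in\cO'_+$ independent of $\epsilon$, and then for all $b\in\cO'_+$ by linearity. It remains to show that each $S_i$ vanishes on $\Lambda$.

Moving $\partial/\partial v_h$ past $U$ shifts $\nabla$ by a constant. Hence $\partial\cK/\partial v_h=UQ_h\,\partial\cK_0/\partial v_h$ with $Q_h\in1+\epsilon\sD$. By \eqref{eq:WKB},
\[
\frac{\partial\cK}{\partial v_h}=-z\sum_i\exp(-S_i/z)\,b_{hi},\qquad
b_{hi}\equiv\frac{\partial x_i}{\partial v_h}\exp\frac{V(x_i,0)-V(x_i,z)}z\pmod\epsilon,
\]
with $b_{hi}\in\cO'_+$. Taking the coefficient of $z^0$ gives
\[
\frac{\partial G}{\partial v_h}=\sum_iM_{hi}S_i,\qquad M_{hi}=\sum_{p\ge0}\frac{(-S_i)^p}{(p+1)!}\,[z^p]b_{hi}.
\]
Modulo $\epsilon$, the matrix $M$ is the Jacobian matrix $(\partial x_i/\partial v_h)$ times a diagonal matrix of units. So $M$ is invertible, and $S_i=0$ on $\Lambda$.
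\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:D}]
Put $E_0=(\cI_0,\cK_0)$. For $\rho\in\Q[x,z][[y,v,\epsilon]]$ put
\[
E[\rho]=\Big(\red_0\big(\rho\exp(-f/z)\big),\ \sum_i\int_0^{x_i}\rho\exp(-V/z)\,dx\Big).
\]
Then $z^{-1}E_0=-E[1]$ and $\partial E_0/\partial y^a_d=E[x^az^d]$. Let $\mathcal N$ be the sum of $0\oplus z\mathcal B$ and the set of all $E[\rho]$. For a vector field $\eta$ we have
\[
z\eta\,E[\rho]\equiv E[z\eta(\rho)-\rho\,\eta(f)]\pmod{0\oplus z\mathcal B},
\]
so $\mathcal N$ is a $\sD$-module.

The map $\red_0$ annihilates $(z\partial_x+rx^{r-1})x^{i+1}$ for all $i\ge0$. Integrating an exact differential in the second component, we obtain
\[
E\big[rx^r\rho+z\partial_x(x\rho)-x\rho\,\partial_xf\big]\in0\oplus z\mathcal B .
\]
This relation reduces any argument of $E$ to one of degree less than $r$ in $x$: use descending induction on the degree, order by order in $y$. Thus every element of $\mathcal N$ has the form $\zeta E_0+(0,zb)$, where $\zeta$ is a vector field in the $y$-directions and $b\in\mathcal B$.

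For such an element,
\[
U\big(\zeta E_0+(0,zb)\big)-\zeta UE_0-(0,zUb)=U(\zeta-U^{-1}\zeta U)E_0\in\epsilon\,U\mathcal N .
\]
By iteration, every element of $U\mathcal N$ has the form $\zeta UE_0+(0,zUb)$. This applies to $\cP UE_0=U(U^{-1}\cP U)E_0$. By \eqref{eq:U} we get $\cP\cI=\zeta\cI$ and $\cP\cK=\zeta\cK+zUb$. The non-negative part of the first equation says that $\zeta=D_{\cP\cI}$. Lemma \ref{lem:WKB} gives the second assertion.

For $\be=\bc$ omit the second component. The map $\red_0$ is then reduction modulo $x^r-1$, so the reduction of the degree is immediate. The rest is unchanged.
\end{proof}

\subsection{Equations for the potential}

We first record the closed mirror theorem in the form we need. The argument is that of \cite{CCIT,CR}; for $\be=\xi$ compare \cite{Bu,GKT1}.

\begin{lem}\label{lem:closedmirror}
We have $\cI(y)=\cJ(t(y))$.
\end{lem}

\begin{proof}
For $\be=1$, the series $\cJ$ is that of a point, with coefficients in $\Q[x]/(x^r-1)$. The claim is then the standard description of the Lagrangian cone of a point as the union of the spaces $z\exp(-\tau/z)\,\Q[z]$ \cite{Gi}.

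Next let $\be=\bc$, not necessarily even, and regard $\cI$ as a function of $t$. By \eqref{eq:L}, the $\epsilon$-derivative of the mirror map is $[L\cI-\Theta\cI]_+$. So the $\epsilon$-derivative of $\cI$ at fixed $t$ is
\[
L\cI-\Theta\cI-D_{L\cI-\Theta\cI}\,\cI=D_{\Theta\cI}\,\cI-\Theta\cI,
\]
by Proposition \ref{prop:D}. This is the equation of Lemma \ref{lem:closedRR}, so the claim holds in this case.

Finally, apply this to $\be=(1+\lambda\epsilon\xi)\bc(\xi)$. In both $\cI$ and $\cJ$, the coefficient of $\phi_a$ times a monomial of total twist $a+rq$ is a polynomial in $\lambda$ of degree at most $q$. Its coefficient of $\lambda^q$ is $\epsilon^q$ times the corresponding coefficient for $\be=\xi\,\bc$. The number $q$ is additive under substitution of the mirror map, so the identity passes to these top coefficients.
\end{proof}

\begin{prop}\label{prop:B}
The series $\Phi=\hat F^\bc$ satisfies \eqref{eq:TRR}, \eqref{eq:RR} and
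\begin{equation}\label{eq:HJ}
\partial_\epsilon\Phi=D_{\Theta\cJ(\tilde t)}\,\Phi .
\end{equation}
\end{prop}

\begin{proof}
Apply Proposition \ref{prop:D} to $\cP=L$. On $\Lambda$ we get $\partial_\epsilon G=D_{L\cI}\cG$. The chain rule gives $\partial_\epsilon G=\partial_\epsilon\cG+D_{L\cI-\Theta\cI}\cG$. So $\partial_\epsilon\cG=D_{\Theta\cI}\cG$ on $\Lambda$, which is \eqref{eq:HJ}.

Let $\zeta$ be a vector field in the $y$-directions, and put $w=z\zeta\cI$. On both $\cI$ and $\cK$, the operator $z\,\partial/\partial y^a_d$ acts as $\partial/\partial y^a_{d+1}$. So $z\zeta$ acts on both as one vector field, which must be $D_w$. For any vector field $\eta$, the operator
\[
\sum_{a}\sum_{d\ge0}w^a_d\,\eta\,\partial_{a,d}=\eta D_w-D_{\eta w}
\]
therefore acts on $\cI$ and $\cK$ as $\cP=z\eta\zeta-D_{\eta w}\in z^{-1}\sD$. We have $[\cP\cI]_+=0$. By Proposition \ref{prop:D}, $\sum w^a_d\,\eta\,\partial_{a,d}\cG=0$ on $\Lambda$. The chain rule now gives
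\[
D_{w(\tilde t)}\,\partial\Phi=0 .
\]
For $\zeta=\partial_{a,d}$ this is \eqref{eq:TRR}. For $\zeta=-\partial/\partial y^0_d$ we have $w=z^d\cJ$, and hence $D_{\Theta_0\cJ(\tilde t)}\partial\Phi=0$. Subtracting this from the derivative of \eqref{eq:HJ} gives \eqref{eq:RR}.
\end{proof}

\section{Comparison in the open $r$-spin case}\label{sec:base}

\begin{prop}\label{prop:base}
We have $F^1=\hat F^1$.
\end{prop}

The proof compares TRRs taken with respect to different markings, as in \cite[Section 6]{TZ2}. It needs the following values. In this section $m=1$, and we omit descendant indices equal to zero.

\begin{lem}\label{lem:initial}
\begin{itemize}
\item[(a)] $\langle\tau^{2H-1}\sigma_\h\sigma_\h\rangle=1$.
\item[(b)] $\langle\tau^a\tau^{a'}\rangle=0$ if $a+a'=r-1$ and $a,a'\ge H$.
\item[(c)] $\langle\tau^H\tau^H\tau^{r-1}\rangle=0$ if $r=2H$.
\end{itemize}
\end{lem}

\begin{proof}
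(a) This is the case $K=1$ of \cite[Lemma 6.9]{TZ2}.

(b) The moduli space is an interval. One end is a contracted boundary. The other has an illegal half-node of twist $2\min(a,a')>2\h$, so no point insertion takes place. The bundle $|J|$ has degree zero. A section which is positive on the boundary circle of every disk is canonical and vanishes nowhere.

(c) Let $\overline{\mathcal M}$ be the piece of the one-vertex graph. Every boundary node cuts off a disk carrying a single marking, of twist $a_i$ say. The Witten bundle $\W_i$ of that disk has rank one, and its half-node is illegal, of twist $2r-2-2a_i\le2\h$. Point insertion replaces it by a disk with two internal points. The moduli space of such disks is an interval ending in a contracted boundary, over which $\W_i$ has a positive section.

Thus $\tM$ is $\overline{\mathcal M}$ with collars attached along three faces. It suffices to find a nowhere vanishing multisection on $\overline{\mathcal M}$ which is positive at contracted boundaries, and whose $\W_i$-component is positive on the $i$-th face.

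Given $p\in\overline{\mathcal M}$, choose a non-special boundary point on each of the disks cut off as above. If there are none, choose any boundary point, or the contracted boundary node. Extend these choices continuously to the boundaries of nearby disks. Let $\lambda_p$ be the sum of the evaluations at the chosen points, in trivializations which are positive for the grading. A partition of unity patches the $\lambda_p$ to a linear form $\lambda$ on $\W$.

Every fiber contains a vector which has the required positivity and satisfies $\lambda>0$. If there are boundary nodes, take a vector positive on the cut-off disks and zero elsewhere. If the boundary is contracted, take a vector positive at that node \cite[Proposition 3.12]{TZ2}. Otherwise $|J|$ has even non-negative degree on the open component, and we take a vector positive on the whole boundary. These conditions are open and convex, so a second partition of unity gives the multisection.
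\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:base}]
Both series satisfy \eqref{eq:TRR} and \eqref{eq:vanish}, and have no terms of order less than two. By \eqref{eq:TRR} and induction on $\sum d_i$, it suffices to compare their primary parts. Let $\Phi$ be either primary part, and write $t_a=t^a_0$. The series $\Phi$ is homogeneous of degree $r+1$ for
\[
\deg t_a=r-a,\qquad \deg s_h=h+1 .
\]
For $F^1$ this is the dimension constraint. For $\hat F^1$ it follows by putting $\deg x=1$ and $\deg z=r$. The difference $\Phi-\sum_ht_hs_h$ depends only on $t_H,\dots,t_{r-1}$ and $s$. It has order at least three; for $F^1$ this is Lemma \ref{lem:initial}(b).

For $\bc=1$ the mirror map preserves the primary subspace. On this subspace,
\[
G=\sum_hy_hv_h+\tfrac12\Res fv^2dx-\tfrac13\Res x^rv^3dx+\cdots,
\qquad
t_c=y_c+\frac{c+1}{2r}\sum_{a+a'=r+c}y_ay_{a'}+\cdots.
\]
Hence $\hat F^1$ also has the values in Lemma \ref{lem:initial}, and for $\hat F^1$
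\begin{equation}\label{eq:value}
\langle\tau^{r-H}\tau^{2H-1}\sigma_\h\rangle=-H/r .
\end{equation}
The case $d=0$ of \eqref{eq:TRR} says that a certain one-form is exact. Its differential is
\begin{equation}\label{eq:omega}
\sum_c\mathrm d\big(C^c_{a,0}(\tilde t)\big)\wedge\mathrm d\Big(\frac{\partial\Phi}{\partial t_c}\Big)=0 .
\end{equation}
Suppose that the two primary parts differ, and let $R$ be the part of lowest order of their difference. Write $r=NH+\rho$ with $0\le\rho<H$, so that $N\ge2$.

\proofpart{1}{Reduction to two numbers}
Put $\theta_{-h-1}=s_h$, and $\theta_a=t_a$ for $a\ge H$. The indices range over $[-H,-1]\cup[H,r-1]$. Let $\partial_i=\partial/\partial\theta_i$, and set $\partial_0=\partial_r=0$. The linear part of $C^c_{1,0}$ is $t_{c-1}$, or zero if $c=0$. So the lowest-order part of the difference of the two equations \eqref{eq:omega} with $a=1$ is $\sum_i\mathrm d\theta_i\wedge\mathrm d(\partial_{i+1}R)=0$. That is,
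\[
\partial_{i+1}\partial_{i'}R=\partial_i\partial_{i'+1}R .
\]
Consider a correlator of $R$ with $k$ boundary and $l$ internal insertions. By this relation it does not change when one index is raised and another is lowered. By homogeneity it therefore depends only on its \emph{type} $(k,l)$.

Let $E$ be the total excess of the indices over the lower ends of their ranges. The correlator vanishes if such moves can push an index past the upper end of its range. So it vanishes unless $E\le H-1$ when $k\ge1$, and unless $E\le r-H-1$ when $k=0$. Homogeneity reads $l(r-H)+kH-E=r+1$. Since $r\ge2H$ and $k+l\ge3$, the only possible types are
\[
(N+1,0),\quad(2,1),\qquad\text{and, if }r=2H,\quad(1,2),\quad(0,3).
\]
Lemma \ref{lem:initial} excludes $(2,1)$ and $(0,3)$.

\proofpart{2}{A relation on a plane}
The function $\mathsf C^c_{a,i}=\partial C^c_{a,0}/\partial t_i$ is homogeneous of degree $a+i-c$, and equals $1$ if $c=a+i$. By the string equation it is independent of $t_0$, and $\mathsf C^c_{a,0}=\delta^c_a$. Put $b=r-H$. Expanding $\cI$ to third order gives
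\begin{equation}\label{eq:four}
\frac{\partial\mathsf C^\rho_{H,b}}{\partial t_\rho}=\frac{\rho+1}r-\frac1r=\frac\rho r .
\end{equation}
Evaluate \eqref{eq:omega} with $a=H$ on $(\partial/\partial s_\rho,\partial/\partial t_b)$. Restrict to the plane on which only $s=s_\h$ and $t=t_b$ are non-zero. Both variables have degree $H$, so homogeneous functions whose degree is not divisible by $H$ vanish there. With subscripts denoting derivatives, what remains is
\begin{equation}\label{eq:plane}
\Phi_{s_\rho s_\h}\Phi_{t_bt_{2H-1}}+\sum_{c\equiv\rho\ (H)}\mathsf C^c_{H,b}(\tilde t)\,\Phi_{s_\rho t_c}
=\Phi_{s_\rho t_b}\Big(\Phi_{s_\rho t_{H+\rho}}+\mathsf C^\rho_{H,\rho}(\tilde t)\Big).
\end{equation}

\proofpart{3}{The type $(1,2)$}
Here $r=2H$, $\rho=0$ and $b=H$. The function $\mathsf C^0_{H,H}(\tilde t)$ is a multiple of $t^2$, and $\mathsf C^H_{H,H}(\tilde t)=\kappa t$ for a closed correlator $\kappa$. By Part 1, both potentials have $\langle\tau^H\sigma_0\sigma_\h\rangle=1$ and $\langle\tau^H\tau^H\tau^{r-1}\rangle=0$. So the coefficient of $st$ in \eqref{eq:plane} is
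\[
\langle\tau^H\tau^{r-1}\sigma_\h\rangle+\kappa=2\langle\tau^H\tau^H\sigma_0\rangle .
\]
In passing from one potential to the other, the two correlators change by the same amount. That amount must be zero. In particular \eqref{eq:value} now holds for both potentials, for every $r$ and $\h$.

\proofpart{4}{The type $(N+1,0)$}
Put $g=\langle\sigma_\rho\sigma_\h^N\rangle$ and set $t=0$. Then the only non-zero component of $\tilde t$ is $\tilde t_\rho=-gs^N/N!$, of degree $NH$. So the only closed factor in \eqref{eq:plane} which survives is $\mathsf C^\rho_{H,b}$. By \eqref{eq:value} and \eqref{eq:four}, the left-hand side is
\[
-\Big(\frac{NH}r+\frac\rho r\Big)\frac{gs^N}{N!}=-\frac{gs^N}{N!}.
\]
Hence $g=-N\langle\tau^b\sigma_\rho\sigma_\h^{N-1}\rangle\langle\tau^{H+\rho}\sigma_\rho\sigma_\h\rangle$. The correlators on the right have an internal marking and at most $N+1$ markings. Since $R$ can only have type $(N+1,0)$, they agree for the two potentials. Thus $R=0$, a contradiction.
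\end{proof}

\section{The mirror formula and the Calabi--Yau case}\label{sec:end}

The following is the precise form of Theorem \ref{thm:intro2}.

\begin{thm}\label{thm:twisted}
For every even $\bc$ we have $F^\bc=\hat F^\bc$. In particular $F^\bc$ satisfies \eqref{eq:HJ}.
\end{thm}

\begin{proof}
Both series satisfy \eqref{eq:RR}, by Theorem \ref{thm:RR} and Proposition \ref{prop:B}, and both vanish at $t=s=0$. This determines each coefficient of $\epsilon$ from the lower ones. The series agree at $\epsilon=0$ by Proposition \ref{prop:base}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

For $n=0$ this is Proposition \ref{prop:base}. Let $n\ge1$ and $\bc=(1+\epsilon\xi^2)^n$. Multiply $t^a_d$, $y^a_d$ and $u_a$ by $\lambda^{2na}$. Multiply $s_h$ and $v_h$ by $\lambda^{n(r-2-2h)}$. Put $\epsilon=\lambda^{-2r}$, and divide $F^\bc$ and $G$ by $\lambda^{n(r-2)}$. These changes preserve the form of \eqref{eq:main}.

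A term of $F^\bc$ or $G$ with rank $e$ and a factor $\epsilon^i$ acquires the factor $\lambda^{r(ne-2i)}$. Here $2i\le ne$, because $p_i(\W)=0$ for $2i>e$ and $\Pi_e$ has degree $n\lfloor e/2\rfloor$ in $\epsilon$. Similarly, a term of the mirror map coming from $x^{a+rq}$ acquires $\lambda^{2r(nq-i)}$, with $i\le nq$. So all coefficients are polynomials in $\lambda$, and we may put $\lambda=0$.

By \eqref{eq:top}, the series $F^\bc$ becomes $F$. The series $\be$ becomes $\xi^m$, and $\Pi_e$ becomes $\varpi_e^{2n}z^{ne}$. The coefficient of $z^0$ in \eqref{eq:K} then selects the terms with $l+j-1=ne+\sum d_i$. This is the condition $me+2\sum d_i=k+2l-3$. In every non-zero term $ne$ is even, so the sign is $(-1)^{j+\sum d_i}$. This is \eqref{eq:G}. \qed

\medskip
For $m\ge3$ the series $G$ is odd in $v$, so $F$ is odd in $s$. This recovers \cite[Proposition 7.2]{TZ2}.

\subsection{Proof of Corollary \ref{cor:CY}}

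Here $r=m=2H+1$. Restrict to $f=yx+z\log I_0(y)$ and $v(x)=vx^{-H}$, where $y$ and $v$ are now single variables. Then
\[
\cI=\sum_{a}(-z)^{1-a}\frac{I_a}{I_0}\,\phi_a ,
\]
so the only non-zero component of the mirror map is $t^1_0=I_1/I_0$. In \eqref{eq:K}, with $\Pi_e=\varpi_e^{r-1}z^{He}$, the residue selects $l+j=H(e+1)-1$. Summing over $j$ gives $\cK=(-z)^{1-\h}\,T(y,v)/I_0$, where
\[
T(y,v)=\sum_{e\text{ even}}\varpi_e^{r-1}\int_0^v\xi^e\,\frac{(y-\xi^2)^{H(e+1)-1}}{(H(e+1)-1)!}\,d\xi .
\]
Euler's beta integral gives $T(y,\sqrt y)=\cT(y)$, with $d=e+1$.

The dimension constraint now reads $\sum(a_i+d_i-1)+\sum(\h-h_i)=\h-1$, and the mirror map preserves the weights $a+d-1$. So on our locus $\partial G/\partial v_h=0$ for $h\ne1$, and $\partial_{h,0}\cG=0$ for $h<\h$. The same summation as above gives
\[
\frac{\partial G}{\partial v_1}=\frac1{I_0}\sum_{e\text{ even}}\varpi_e^{r-1}v^e\,\frac{(y-v^2)^{He+1}}{(He+1)!}.
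\]
Thus the curve $v=\sqrt y$ lies in $\Lambda$. It consists of the critical points of \eqref{eq:main} for $t=0$, $s_0=\dots=s_{\h-1}=0$ and $s_\h=\partial_{\h,0}\cG$. At these points $-\partial F/\partial s_1=u_1=I_1/I_0$.

To compute $s_\h$, extend the $\cD_i$ to vector fields tangent to our locus which keep $v$ fixed. Put $\cP=(-z)^{\h-1}\cD_\h\cdots\cD_1$. On the locus, $[\cP\cI]_+=\phi_\h$. Proposition \ref{prop:D} remains valid for $\be=\xi^m$: the rescaling above and the specialization $\lambda=0$ give it for monomials in $z$ and the operators $z\,\partial/\partial y^a_d$, divided by $z$, and the case of $\cP$ follows by linearity. Therefore
\[
s_\h=\cD_\h\cdots\cD_1\big(T(y,v)/I_0\big)\big|_{v=\sqrt y}.
\]
The difference $T(y,v)-T(y,\sqrt y)$ vanishes to order $\h+1$ at $v=\sqrt y$. So we may substitute before differentiating, which proves the first assertion.

For the second, put $A_d=(rd)!!/(d!!)^r$ for all odd $d\in\mathbb Z$, extending the double factorial by its recursion. Then $A_{-d}=(-1)^H((d-2)!!)^r/(rd-2)!!$ for $d>0$. The recursion for $A_{d+2}/A_d$ says that the bilateral series $\sum A_dQ^{d/2}$ is formally annihilated by the Picard--Fuchs operator
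\[
\vartheta^{r-1}-rQ\prod_{i=1}^{r-1}(r\vartheta+i),\qquad \vartheta=Q\frac d{dQ}.
\]
Hence this operator takes both $\cT^{CY}$ and $(-1)^\h2^{1-\h}y\cT$ to $2^{2-r}r!!\,Q^{1/2}$. Its kernel is spanned by $yI_0,\dots,yI_{r-2}$. \qed

\medskip
For the quintic, the proof shows that the critical value of $F$ in $s_1$ at $t^1_0=I_1/I_0$ is $\cT/I_0$. This is the series of \cite[Section 2.3]{AL}, for one of the two branches of $\sqrt y$. The first two non-zero numbers are
\[
\langle(\sigma^1)^3\rangle=-2,\qquad
\langle(\sigma^1)^{13}\rangle=\frac23\cdot13!\,\Big(\frac1{45045}-\frac1{50000}\Big)=\frac{1141632}{125}.
\]

\end{document}
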